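# Sharp hardness of pricing on graphs, hypergraphs and trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee proved that, under the Unique Games Conjecture, Graph Pricing has no $(1/4+\varepsilon)$-approximation for any fixed $\varepsilon>0$. We strengthen this in three ways, without using Unique Games.

1. The error $\varepsilon$ can vanish with the input length $N$. It can be $(\log N)^{-c}$ if $\mathrm P\ne\mathrm{NP}$, and $2^{-(\log N)^{1-\gamma}}$ if NP has no quasi-polynomial algorithms.
2. For customers who want $k$ items, the approximation threshold is exactly $\frac1k(1-\frac1k)^{k-1}$, for every $k\ge2$.
3. Graph Pricing is the tollbooth problem on stars. On general trees with $m$ edges, we show that every constant factor is NP-hard and that $(\log m)^{1-\gamma}$ is quasi-NP-hard. This nearly matches the known $O(\log m/\log\log m)$-approximation.

## 1. Introduction

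A seller assigns nonnegative prices to items in unlimited supply. Each customer has a set of items, a budget and a weight.

- A *single-minded* customer pays the sum of the prices in her set if it is within her budget, and pays nothing otherwise.
- A *unit-demand* customer does the same with the minimum in place of the sum.

The seller maximizes the weighted sum of payments. In *$k$-Hypergraph Pricing* all sets have size at most $k$, and *Graph Pricing* is the single-minded case $k=2$. In the *tollbooth problem on trees*, the items are the edges of a tree and each customer single-mindedly wants a path [GHK+05].

As in [Lee15], several customers may want the same set. Numbers are written in binary, and $N$ is the input length. We write $\mathrm{QP}=\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$ and $[n]=\{1,\dots,n\}$.

### 1.1 Best previous results

**Graph Pricing.** Balcan and Blum [BB07] gave a $1/4$-approximation. Improving on Khandekar et al. [KKMS09], Lee [Lee15] proved Unique Games hardness of $1/4+\varepsilon$ for fixed $\varepsilon$. A proof of the Unique Games Conjecture has since been announced [OAI26], which makes this an NP-hardness result. We therefore regard NP-hardness of $1/4+\varepsilon$ for fixed $\varepsilon$ as known. I know of no earlier result with $\varepsilon\to0$ at an explicit rate.

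**Hypergraphs.** The Balcan–Blum algorithm has ratio
$$\alpha_k=\tfrac1k\bigl(1-\tfrac1k\bigr)^{k-1}\sim\tfrac1{ek}.$$
Chalermsook, Laekhanukit and Nanongkai [CLN13] ruled out ratio $1/k^{1-\varepsilon}$ for large $k$. To my knowledge, the threshold was not known for any $k\ge3$.

For $\chi$-partite graphs, [CKLN13] gave better ratios than $1/4$. They showed that for even $\chi$, improving these is as hard as beating $1/4$ in general.

**Trees.** Gamzu and Segev [GS10] gave an $O(\log m/\log\log m)$-approximation for unit weights, where $m$ is the number of tree edges. The problem is APX-hard [GHK+05]. The best hardness factor I know is $4-\varepsilon$, inherited from Graph Pricing.

### 1.2 New results

An instance is *$\chi$-coloured* if its items come with colours in $[\chi]$ and no customer wants two items of the same colour. For $\chi\ge k$, let
$$\beta_{k,\chi}=\max_{1\le s\le\chi}\ \frac s\chi\cdot\binom{\chi-s}{k-1}\Big/\binom{\chi-1}{k-1}.$$
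For example, $\beta_{k,k}=1/k$ and $\beta_{2,3}=1/3$.

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. Fix $k\ge2$ and either buying rule. Let $\rho=\alpha_k$ for $k$-Hypergraph Pricing, or $\rho=\beta_{k,\chi}$ for its $\chi$-coloured version with fixed $\chi\ge k$. No polynomial-time algorithm achieves, for all large $N$, the ratio*

- *(a) $\rho+(\log N)^{-c}$, unless $\mathrm P=\mathrm{NP}$;*
- *(b) $\rho+2^{-(\log N)^{1-\gamma}}$ for a fixed $\gamma\in(0,1)$, unless $\mathrm{NP}\subseteq\mathrm{QP}$;*
- *(c) $\rho+\varepsilon$ for a fixed $\varepsilon>0$, even with unit weights and integer budgets bounded by a constant $B(k,\varepsilon)$, unless $\mathrm P=\mathrm{NP}$.*

Since $\alpha_2=1/4$, each part strengthens Lee's main theorem.

The value $\rho$ is optimal, by the following argument of [BB07]. Choose a random set $S$ of items. Price the other items at $0$ (single-minded) or above all budgets (unit-demand). Price each $i\in S$ optimally for the customers whose only item in $S$ is $i$. Suppose that, for every customer, each of her items is her only item in $S$ with probability at least $\rho$. Comparing item by item with an optimal pricing then gives expected revenue at least $\rho\cdot\mathrm{OPT}$.

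Independent sampling at rate $1/k$ gives $\alpha_k$, and taking $s$ random colour classes gives $\beta_{k,\chi}$. On an $n$-vertex graph, giving each vertex its own colour achieves $\beta_{2,n}\ge\frac14+\frac1{4n}$. So the exponent $1-\gamma$ in (b) is nearly the best possible.

**Theorem 2.** *Consider the tollbooth problem on trees with $m$ edges and unit weights. No polynomial-time algorithm approximates it within*

- *(a) any constant factor, unless $\mathrm P=\mathrm{NP}$;*
- *(b) a factor $(\log m)^{1-\gamma}$ for a fixed $\gamma\in(0,1)$, unless $\mathrm{NP}\subseteq\mathrm{QP}$;*
- *(c) a factor $o(\log m/(\log\log m)^3)$, unless $\mathrm{NP}\subseteq\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$.*

The parameter $m$ is the one in the upper bound of [GS10]. In (b) and (c), the number of customers is quasi-polynomial in $m$.

### 1.3 Ideas and credit

We keep two ideas from [KKMS09, Lee15]. Labels are encoded by widely separated prices, and items are arranged in ordered layers.

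We replace Lee's dictatorship test by a gadget in which each customer biases a single coordinate of a pairwise independent string. Bessel's inequality then suffices for decoding. As a result, the gadget works for arbitrary Label Cover instances and loses only polynomial factors. It is in the spirit of the set-system gadgets used for covering problems [Fei98].

Theorem 1 also needs a $k$-ary substitute for the acyclic digraphs of Alon et al. [ABG+07] used by Lee. We obtain it from moving averages (Lemma 7). Theorem 2 places the gadget at every node of a tree and bounds the revenue by a telescoping entropy (Lemma 9).

## 2. Label Cover

A Label Cover instance $G$ consists of:

- vertex sets $V$ and $U$, with alphabets $[L]$ and $\Gamma$;
- a rational probability distribution on edges $e=(v,u)$, with parallel edges allowed;
- a map $\pi_e:[L]\to\Gamma$ for each edge.

Its value is $\mathrm{val}(G)=\max_{\sigma,\tau}\Pr_e[\pi_e(\sigma(v))=\tau(u)]$. Random vertices are always drawn from the marginals of the edge distribution, and a "random edge at $v$" is drawn from the conditional distribution.

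We call $G$ *regular* if its distribution is uniform on the edges of a biregular multigraph. We call it *$\eta$-mixing* if
$$\operatorname{Var}_v\bigl(\mathbb E[\varphi(u)\mid v]\bigr)\le\eta\qquad\text{for all }\varphi:U\to[0,1].$$

A *reduction with error $\eta$* maps satisfiable 3CNF formulas of size $n$ to instances of value $1$. Given an unsatisfiable formula, it outputs an instance of value at most $\eta$ or reports that the formula is unsatisfiable. We use two published reductions, valid for $\eta=\eta(n)\le1/2$.

**Fact A** (PCP theorem and parallel repetition [ALM+98, Raz98]; see [Fei98]). There is a reduction with error $\eta$ that runs in time $n^{O(\log(1/\eta))}$ and outputs regular instances with alphabets of size $\eta^{-O(1)}$.

**Fact B** (Moshkovitz–Raz [MR10]). There is a reduction with error $\eta$ whose instances have $n^{1+o(1)}\eta^{-O(1)}$ equally likely edges and alphabets of size $\exp(\eta^{-O(1)})$. Its running time is polynomial in these quantities.

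Mixing can be added by grouping left vertices, much as in fortification [Mos14].

**Lemma 3.** *Let $G$ have equally likely edges and let $D\ge1$. In time $\mathrm{poly}(|G|,D,L^D)$ one can construct a $(1/D)$-mixing instance $G'$, with alphabets $[L]^D$ and $\Gamma$, such that $\mathrm{val}(G')\le2\,\mathrm{val}(G)$, and $\mathrm{val}(G')=1$ if $\mathrm{val}(G)=1$. If $G$ is regular, one can also make $G'$ regular, in time $|G|^{O(D)}$.*

*Proof.* Let $E$ be the edge set. Take the smallest field $F$ of characteristic two with $|F|\ge\max(|E|,D)$. Fix distinct $t_1,\dots,t_D\in F$ and a surjection $F\to E$ with fibres of size at most $2|F|/|E|$.

A new left vertex is a uniform pair $(a,b)\in F^2$. Let $v_i$ be the left endpoint of the edge assigned to $a+t_ib$. The $v_i$ are pairwise independent, and the law of each is pointwise at most twice the original marginal.

A new label is a tuple $(j_1,\dots,j_D)$. A new edge chooses a uniform $i\in[D]$ and a random edge $e=(v_i,u)$ at $v_i$. It goes to $u$ and projects the tuple to $\pi_e(j_i)$.

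Perfect completeness is preserved. For a fixed right labelling $\tau$, the new value is at most
$$\mathbb E_{a,b,i}\max_j\Pr_{e\text{ at }v_i}[\pi_e(j)=\tau(u)]\le2\,\mathrm{val}(G).$$
The conditional mean of $\varphi(u)$ is an average of $D$ pairwise independent $[0,1]$-valued variables, so its variance is at most $1/D$.

For the regular version, use all tuples in $V^D$ as left vertices instead. ∎

Lemma 3 is too expensive for Theorem 1(b). There we use the following statement, proved in Section 6 by standard algebraic PCP methods.

**Proposition 4.** *For $\eta=\eta(n)\le1/2$, there is a reduction with error $\eta$ that outputs $\eta$-mixing instances and runs in time $((\log n)/\eta)^{O(\log^4n)}$.*

## 3. The gadget

Fix a Label Cover instance $G$ and a power of two $q\ge2$.

**Cells.** Let $X$ be a multiset of functions $x:\Gamma\to\{0,1\}$ such that, for uniform $x\in X$, the bits $x(\gamma)$ are pairwise independent with mean $1/q$. We can take $|X|\le(2q|\Gamma|)^2$. To do so, embed $\Gamma$ in a field of characteristic two and size at least $q$. Fix a subset $S$ of density $1/q$, and use the functions $x(\gamma)=\mathbf 1[a\gamma+b\in S]$.

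A *cell* is an element
$$\omega=(v,g,u,x)\in\Omega:=V\times[q^2]\times U\times X.$$
A *random cell* has four independent coordinates, with $g$ and $x$ uniform. We denote its law by $\mathcal P$.

For $v\in V$ and $j\in[L]$, define a distribution $\mathcal D_{v,j}$ on cells $(v',g',u',x')$ as follows.

1. Draw $v'$ and $g'$ as in a random cell, independently of everything else.
2. Draw a random edge $e=(v,u')$ at $v$.
3. Draw $x'$ uniformly from $X$, conditioned on $x'(\pi_e(j))=1$.

Define $\mathcal D_v$ in the same way, but without the conditioning. Then
$$\mathbb E_v\mathcal D_v=\mathcal P,\qquad\mathcal D_{v,j}\le q\,\mathcal D_v\ \text{ pointwise}.\tag{1}$$
We write $\mathcal D(f)$ for the mean of $f$ under $\mathcal D$, and $t_+=\max(t,0)$.

**Lemma 5.**

*(i) If $\mathrm{val}(G)=1$, there are $\sigma:V\to[L]$ and $Z\subseteq\Omega$ such that $\mathcal P(Z)=1/q$ and every $\mathcal D_{v,\sigma(v)}$ is supported on $Z$.*

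*(ii) If $\mathrm{val}(G)\le q^{-4}$, then every $f:\Omega\to[0,1]$ satisfies*
$$\mathbb E_v\max_j\bigl(\mathcal D_{v,j}(f)-\mathcal D_v(f)\bigr)_+\le2/q.$$

*(iii) If in addition $G$ is $q^{-4}$-mixing, then*
$$\mathbb E_v\max_j\bigl(\mathcal D_{v,j}(f)-\mathcal P(f)\bigr)_+\le3/q.$$

*Proof.* (i) Take a satisfying labelling $(\sigma,\tau)$ and let $Z=\{(v,g,u,x):x(\tau(u))=1\}$.

(ii) Let $f_u(x)=\mathbb E_{v',g'}f(v',g',u,x)$, and put
$$\Delta_u(\gamma)=\mathbb E[f_u\mid x(\gamma)=1]-\mathbb Ef_u=\mathbb E_x\bigl[f_u(x)\,(q\,x(\gamma)-1)\bigr].$$
The functions $q\,x(\gamma)-1$ are orthogonal and have squared norm $q-1$. Bessel's inequality gives $\sum_\gamma\Delta_u(\gamma)^2\le q$. So the list $\Lambda_u=\{\gamma:\Delta_u(\gamma)>1/q\}$ has at most $q^3$ elements. Moreover,
$$\mathcal D_{v,j}(f)-\mathcal D_v(f)=\mathbb E_{e\text{ at }v}\,\Delta_u(\pi_e(j))\le\frac1q+\Pr_{e\text{ at }v}[\pi_e(j)\in\Lambda_u].$$
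Label each $v$ by a $j$ maximizing the last probability. Label each $u$ by a random element of $\Lambda_u$, or arbitrarily if the list is empty. This shows that
$$\mathbb E_v\max_j\Pr_{e\text{ at }v}[\pi_e(j)\in\Lambda_u]\le q^3\,\mathrm{val}(G)\le1/q.$$

(iii) Mixing, applied to $\varphi(u)=\mathbb Ef_u$, gives $\mathbb E_v|\mathcal D_v(f)-\mathcal P(f)|\le q^{-2}$. Add this to (ii). ∎

**Budgets.** Put $M=qL$ and $B_i=M^{iq^2L}$. For $i\ge1$, $g\in[q^2]$ and $j\in[L]$, define a budget and its *window* by
$$b(i,g,j)=B_{i-1}M^{(g-1)L+j},\qquad W(i,g,j)=\bigl(b(i,g,j)/M,\ b(i,g,j)\bigr].$$
For fixed $i$, these windows partition $(B_{i-1},B_i]$.

The purpose of the coordinate $g$ is to stop the second cell from guessing the budget.

**Lemma 6.** *Let $\omega=(v,g,u,x)$ be a random cell. For every $i$ and every $t:\Omega\to\mathbb R$,*
$$\sum_{j\in[L]}\ \Pr_{\omega,\ \omega'\sim\mathcal D_{v,j}}\bigl[t(\omega')\in W(i,g,j)\bigr]\le1/q.$$

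*Proof.* The coordinates $v$ and $g$ are independent. By (1), for fixed $g$ and $j$ the law of $\omega'$ is at most $q\mathcal P$. So the sum is at most $q\cdot q^{-2}\sum_{g,j}\mathcal P[t\in W(i,g,j)]\le1/q$. ∎

**Customers.** We specify customers by random experiments that output a set of items and a budget $b$. To *add an experiment* means to add, for each outcome, a customer of weight $\Pr[\text{outcome}]/b$. The revenue from these customers is $\mathbb E[\text{payment}/b]$.

## 4. Graph and hypergraph pricing

Fix $\chi\ge k$. Throughout this section, $(c_0,\dots,c_{k-1})$ is a uniform tuple of distinct colours in $[\chi]$. We have
$$\max_{y\in[0,1]^\chi}\mathbb E\Bigl[(1-y(c_0))\prod_{i=1}^{k-1}y(c_i)\Bigr]=\beta_{k,\chi}\le\alpha_k+\frac{k^2}\chi.\tag{2}$$

For the equality, the expression is multilinear in $y$. It is therefore maximized at a Boolean vector, and a vector with $s$ zeros gives the term in the definition of $\beta_{k,\chi}$.

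For the inequality, drawing the colours independently changes the expectation by at most $k^2/\chi$. The expectation then equals $(1-\bar y)\bar y^{k-1}\le\alpha_k$, where $\bar y$ is the mean of $y$.

### 4.1 Ordered layers

We use layers $1,\dots,q^2+1$. Writing $\delta_a$ for a point mass, define distributions on layers by
$$\nu_{q^2}=\delta_{q^2+1},\qquad\nu_{a-1}=\tfrac1q\,\delta_a+\bigl(1-\tfrac1q\bigr)\nu_a\quad(1\le a\le q^2).$$
Thus $\nu_a$ is supported on layers strictly greater than $a$.

**Lemma 7.** *Let $\mu_1,\dots,\mu_{q^2+1}\in[0,1]^\chi$ be arbitrary, and let $y_a=\mathbb E_{a'\sim\nu_a}\mu_{a'}$. For uniform $a\in[q^2]$,*
$$\mathbb E\Bigl[(1-\mu_a(c_0))\prod_{i=1}^{k-1}y_a(c_i)\Bigr]\le\beta_{k,\chi}+\frac kq.$$

*Proof.* Let $P(y)=\mathbb E\prod_{i=0}^{k-1}y(c_i)$. We have $y_{a-1}-y_a=(\mu_a-y_a)/q$. Along the segment from $y_a$ to $y_{a-1}$, parametrized by $[0,1]$, the second derivative of $P$ is at most $k^2/q^2$. Taylor's theorem and the exchangeability of the colours give
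$$P(y_{a-1})-P(y_a)\le\frac kq\,\mathbb E_c\Bigl[(\mu_a(c_0)-y_a(c_0))\prod_{i\ge1}y_a(c_i)\Bigr]+\frac{k^2}{2q^2}.$$
Write $1-\mu_a=(1-y_a)-(\mu_a-y_a)$ and use (2) to obtain
$$\mathbb E_c\Bigl[(1-\mu_a(c_0))\prod_{i\ge1}y_a(c_i)\Bigr]\le\beta_{k,\chi}+\frac qk\bigl(P(y_a)-P(y_{a-1})\bigr)+\frac k{2q}.$$
Now average over $a$. The middle term telescopes to at most $1/(kq)$, and $\frac1{kq}+\frac k{2q}\le\frac kq$. ∎

### 4.2 The reduction

**Proposition 8.** *Fix $k$ and a buying rule. From a $q^{-4}$-mixing instance $G$, one can construct in time $\mathrm{poly}(|G|,q,\chi)$ a $\chi$-coloured $k$-Hypergraph Pricing instance such that:*

- *if $\mathrm{val}(G)=1$, then $\mathrm{OPT}\ge1-1/q$;*
- *if $\mathrm{val}(G)\le q^{-4}$, then $\mathrm{OPT}\le\beta_{k,\chi}+6k/q$.*

*Proof.* The items are the triples $(a,c,\omega)\in[q^2+1]\times[\chi]\times\Omega$, and $c$ is the colour. Put $\bar a=a$ for single-minded customers and $\bar a=q^2+2-a$ for unit-demand customers. For each $j\in[L]$, add the following experiment.

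1. Draw a uniform $a\in[q^2]$, distinct colours $c_0,\dots,c_{k-1}$, and a random cell $\omega=(v,g,u,x)$.
2. Independently for $i=1,\dots,k-1$, draw $a_i\sim\nu_a$ and $\omega_i\sim\mathcal D_{v,j}$.
3. The customer wants the *head* $(a,c_0,\omega)$ and the *tails* $(a_i,c_i,\omega_i)$. Her budget is $b=b(\bar a,g,j)$.

For fixed $k$ there are polynomially many outcomes, and all weights and budgets have polynomial bit length.

**Completeness.** Take $\sigma$ and $Z$ from Lemma 5(i). If $\omega\in Z$, price $(a,c,\omega)$ at $0$ (single-minded) or above all budgets (unit-demand). Otherwise price it at $b(\bar a,g,\sigma(v))$.

When the head's cell is outside $Z$ and $j=\sigma(v)$, all tail cells lie in $Z$, so the customer pays her whole budget. The revenue is therefore at least $1-1/q$.

**Soundness.** Fix any prices $p$. Call an item of layer $a$ *active* if its price lies in $(B_{\bar a-1},B_{\bar a}]$. With $W=W(\bar a,g,j)$, we claim that
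$$\frac{\text{payment}}b\le\frac kM+\sum_{i=1}^{k-1}\mathbf 1[p(\text{tail}_i)\in W]+\mathbf 1[p(\text{head})\in W,\text{ no tail is active}].\tag{3}$$
The left side is at most $1$, so it suffices to consider payments in $(kb/M,b]$.

- For a single-minded customer, all her prices are then at most $b$, and the largest lies in $W$. An active tail would cost more than $b$, because $\bar a_i>\bar a$.
- For a unit-demand customer, all her prices exceed $b/M$, and the smallest lies in $W$. An active tail would cost at most $b/M$, because $\bar a_i<\bar a$.

In both cases some price lies in $W$ and no tail is active. This proves (3).

Take expectations in (3) and sum over $j$. The first term contributes $kL/M=k/q$. The second contributes at most $(k-1)/q$, by Lemma 6 applied with the layers and colours fixed.

For the third term, define
$$f_{a,c}(\omega)=\mathbf 1[(a,c,\omega)\text{ is not active}],\qquad F_{a,c}=\mathbb E_{a'\sim\nu_a}f_{a',c}.$$
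Let $\mu_a(c)=\mathcal P(f_{a,c})$. Then $\mathcal P(F_{a,c})=y_a(c)$ in the notation of Lemma 7.

A head's price lies in $W(\bar a,g,j)$ for at most one $j$, and only if the head is active. The tails are conditionally independent. So, for fixed $a$ and colours, the third term contributes at most
$$\mathbb E_\omega\Bigl[(1-f_{a,c_0}(\omega))\max_j\prod_{i\ge1}\mathcal D_{v,j}(F_{a,c_i})\Bigr]\le(1-\mu_a(c_0))\prod_{i\ge1}y_a(c_i)+\frac{3(k-1)}q.$$
Here we used Lemma 5(iii) and the inequality $\prod s_i\le\prod t_i+\sum(s_i-t_i)_+$, valid for $s_i,t_i\in[0,1]$. By Lemma 7, the total revenue is at most $\beta_{k,\chi}+6k/q$. ∎

### 4.3 Proof of Theorem 1

For the coloured problem use the given $\chi$. For the general problem use $\chi=q\ge k$. By (2) and Proposition 8, the ratio of soundness to completeness is at most $\rho+O_k(1/q)$. Any better approximation ratio therefore decides satisfiability.

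**(a)** Take $q=\Theta((\log n)^{2c})$. Apply Fact B with $\eta=q^{-4}/2$, then Lemma 3 with $D=q^4$. The alphabets have size $\exp(q^{O(1)})$, which is polynomial in $n$ if $c$ is a small enough absolute constant. The reduction thus runs in polynomial time, and $1/q=o((\log N)^{-c})$.

**(b)** Choose an integer $A$ with $(A+4)(1-\gamma)<A$, and let $q=2^{\lceil\log n\rceil^A}$. Apply Proposition 4 with $\eta=q^{-4}$. The running time and $N$ are at most $2^{O(\log^{A+4}n)}$. Hence $(\log N)^{1-\gamma}=o(\log q)$, as required.

**(c)** Take $q$ to be a large constant, and use Fact A with the regular version of Lemma 3. Then $L$ is a constant, so the budgets are bounded integers. By regularity, all outcome probabilities have a common denominator of polynomial size. Multiply every weight by this denominator and by the largest budget. Since all budgets are powers of $M$, the weights become polynomially bounded integers. Finally, replace each customer of weight $w$ by $w$ copies. ∎

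## 5. The tollbooth problem on trees

Fix $h\ge2$, and let $q$ be the power of two with $2h\le q<4h$. Let $T$ be the tree whose nodes are the sequences of at most $h$ cells. The children of a node $w$ are the sequences $w\omega$. The edge entering a sequence of length $i$ has *level* $i$. A *random descent* from a node appends independent random cells until it reaches a leaf.

### 5.1 An entropy bound

Mark an arbitrary set of edges of $T$. Let $H(z)\in\{0,1\}$ indicate that the edge entering $z$ is marked. Let $a(z)$ be the probability that a random descent from $z$ meets no marked edge, so that $a=1$ at the leaves.

**Lemma 9.** *For each internal node $w$, let $(\omega,\omega')$ have any joint distribution with both marginals equal to $\mathcal P$, and put*
$$R(w)=\mathbb E\bigl[H(w\omega)\,a(w\omega')\bigr].$$
*If $z_0,\dots,z_h$ is a random descent from the root, then*
$$\sum_{i=1}^h\mathbb E\,R(z_{i-1})\le3\ln h+4.$$

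*Proof.* Write $H_i=H(z_i)$ and $A_i=a(z_i)$. The quantity $\mathbb E[H_iA_i]$ is the probability that the last marked edge of the descent has level $i$. Therefore
$$\sum_{i=1}^h\mathbb E[H_iA_i]\le1.\tag{4}$$

Let $\phi(t)=t\ln(1/t)$, with $\phi(0)=0$. Then $\phi(t)\le1/2$ for all $t\ge0$. Fix $w$ and put $Y(\omega)=(1-H(w\omega))\,a(w\omega)$, so that $\mathbb EY=a(w)=:a$. Define
$$\mathrm{Ent}(w)=\phi(a)-\mathbb E\,\phi(Y).$$
We claim that
$$\mathbb E\bigl[H(w\omega)\,Y(\omega')\bigr]\le3\,\mathrm{Ent}(w).\tag{5}$$

If $a=0$, both sides vanish. Otherwise let $\psi(t)=t\ln(t/a)-t+a$. This function is nonnegative, and $\mathbb E\,\psi(Y)=\mathrm{Ent}(w)$. Since $\psi(0)=a$ and $Y(\omega)=0$ whenever $H(w\omega)=1$, we get
$$a\,\mathbb E\,H(w\omega)\le\mathrm{Ent}(w).$$
The maximum of $t-\psi(t)$ is $(e-1)a$, attained at $t=ea$. Thus $t\le\psi(t)+2a$, and
$$\mathbb E\bigl[H(w\omega)Y(\omega')\bigr]\le\mathbb E\,\psi(Y)+2a\,\mathbb E\,H(w\omega)\le3\,\mathrm{Ent}(w).$$
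This proves (5).

Since $a(w\omega')=Y(\omega')+H(w\omega')a(w\omega')$, inequalities (4) and (5) give
$$\sum_i\mathbb E\,R(z_{i-1})\le1+3\sum_i\mathbb E\,\mathrm{Ent}(z_{i-1}).$$
By the definition of Ent,
$$\mathbb E\,\mathrm{Ent}(z_{i-1})=\mathbb E\,\phi(A_{i-1})-\mathbb E\,\phi(A_i)+\mathbb E[H_i\,\phi(A_i)].$$
The differences telescope to $\phi(A_0)-\phi(1)\le1/2$. Also,
$$\phi(t)=t\ln h+\frac{\phi(ht)}h\le t\ln h+\frac1{2h}.$$
By (4), the terms $\mathbb E[H_i\phi(A_i)]$ therefore sum to at most $\ln h+1/2$. Hence $\sum_i\mathbb E\,\mathrm{Ent}(z_{i-1})\le\ln h+1$, and the lemma follows. ∎

Because Lemma 9 allows any coupling, the next reduction needs no mixing.

### 5.2 The reduction

For every $i\in[h]$ and $j\in[L]$, add the following experiment.

1. Draw a sequence $w$ of $i-1$ independent random cells, and a further random cell $\omega=(v,g,u,x)$.
2. Draw $\omega'\sim\mathcal D_{v,j}$. Let $z$ be the leaf reached by a random descent from $w\omega'$.
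3. If $\omega'\ne\omega$, the customer wants the path from $w\omega$ to $z$ and has budget $b=b(i,g,j)$. If $\omega'=\omega$, there is no customer, and we count the payment as zero.

The customer's path consists of the *head edge*, from $w\omega$ to $w$, and the *tail path*, from $w$ to $z$.

**Proposition 10.** *If $\mathrm{val}(G)=1$, then $\mathrm{OPT}\ge h/2$. If $\mathrm{val}(G)\le q^{-4}$, then $\mathrm{OPT}\le3\ln h+7$.*

*Proof.* **Completeness.** Take $\sigma$ and $Z$ from Lemma 5(i). Consider the level-$i$ edge entering $w\omega$, where $\omega=(v,g,u,x)$. Price it at $b(i,g,\sigma(v))$ if no cell of $w\omega$ lies in $Z$, and at $0$ otherwise.

Suppose that no cell of $w\omega$ lies in $Z$ and that $j=\sigma(v)$. Then $\omega'\in Z$, so $\omega'\ne\omega$ and the entire tail path is free. The customer pays her whole budget. Level $i$ thus earns at least $(1-1/q)^i\ge1-h/q\ge1/2$.

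**Soundness.** Fix any prices. Mark an edge of level $i$ if its price exceeds $B_{i-1}$, and define $H$ and $a$ accordingly.

Fix $i$ and $w$. Let $p_0$ be the price of the head edge, let $t$ be the total price of the tail path, and let $W=W(i,g,j)$. If $2b/M<p_0+t\le b$, then $p_0$ or $t$ lies in $W$. Hence
$$\frac{\text{payment}}b\le\frac2M+\mathbf 1[t\in W]+\mathbf 1[p_0\in W]\,\mathbf 1[t\le b].$$
Take expectations and sum over $j$. The first term contributes $2/q$. Once the cells appended in the descent are fixed, $t$ is a function of $\omega'$ alone. So the second term contributes at most $1/q$, by Lemma 6.

For the third term, $p_0\in W$ holds for at most one $j$, and it forces $H(w\omega)=1$. The event $t\le b\le B_i$ forces every edge of the descent from $w\omega'$ to be unmarked, because these edges have level at least $i+1$. Put $f(\omega')=a(w\omega')$. By Lemma 5(ii), the third term contributes at most
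$$\mathbb E_\omega\Bigl[H(w\omega)\max_j\mathcal D_{v,j}(f)\Bigr]\le\mathbb E_\omega\bigl[H(w\omega)\,\mathcal D_v(f)\bigr]+\frac2q.$$
The last expectation is $R(w)$ for the coupling $\omega\sim\mathcal P$, $\omega'\sim\mathcal D_v$. By (1), both marginals of this coupling are $\mathcal P$.

Average over $w$, sum over $i$, and apply Lemma 9. The revenue is at most $3\ln h+4+5h/q\le3\ln h+7$. ∎

### 5.3 Proof of Theorem 2

Apply Fact A with $\eta=q^{-4}$. Then $L=h^{O(1)}$ and $|\Omega|=n^{O(\log h)}$. So the number $m$ of tree edges satisfies
$$h\le\log_2m\le O(h\log h\log n).$$

Let $d$ be the left degree of $G$. Every outcome probability is an integer multiple of $1/(d|\Omega|^{h+1})$, and every budget divides $B_h=2^{h^{O(1)}}$. Multiply the weights by $d|\Omega|^{h+1}B_h$ and replace weights by copies. In time $n^{h^{O(1)}}$, this gives a unit-weight instance with gap $\Omega(h/\log h)$.

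**(a)** Take $h$ to be a large constant.

**(b)** Take $h=\lceil(\log n)^{1/\gamma}\rceil$. The running time is quasi-polynomial, and
$$(\log m)^{1-\gamma}=O\bigl(h^{1-\gamma^2}\log h\bigr)=o(h/\log h).$$

**(c)** Take $h=\lceil n^\delta\rceil$ for an arbitrarily small fixed $\delta>0$. The running time is $2^{n^{O(\delta)}}$. Also $\log m=O_\delta(h\log^2h)$, so $\log m/(\log\log m)^3=O_\delta(h/\log h)$. ∎

## 6. Proof of Proposition 4

This section is needed only for Theorem 1(b), and its notation is local. The construction is a standard manifold-versus-point PCP (compare [ALM+98, MR10]), using the zero-on-subcube identity as in [BS08]. We give the details in order to verify mixing. Degrees are total degrees unless stated otherwise.

### 6.1 The low-degree test

**Fact C** (Harsha, Kumar, Saptharishi and Sudan [HKSS24], improving [AS03]). There is an absolute constant $\tau>0$ with the following property. Let $F$ be a finite field, let $(d/|F|)^\tau<\delta<1/2$, and let $f:F^R\to F$. Assign a univariate polynomial of degree at most $d$ to each line. Suppose that, for a random line and a random point on it, this polynomial agrees with $f$ with probability at least $2\delta$. Then some polynomial of degree at most $d$ agrees with $f$ on at least a $\delta$ fraction of $F^R$.

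We need the usual list-decoding consequence.

**Lemma 11.** *There is an absolute constant $K$ with the following property. Let $d\ge1$, $0<\delta<1/2$ and $|F|\ge(2d/\delta)^K$. For every $f:F^R\to F$ there are at most $4/\delta$ polynomials $Q_i$ of degree at most $d$ such that, with $S=\bigcup_i\{u:Q_i(u)=f(u)\}$,*
$$\mathbb E_{y,z\in F^R}\ \max_{\deg P\le d}\ \Pr_{\mu\in F}\bigl[P(\mu)=f(y+\mu z),\ y+\mu z\notin S\bigr]\le3\delta.$$

*Proof.* List all polynomials of degree at most $d$ that have agreement at least $\delta/2$ with $f$. Two of them agree on at most a $d/|F|$ fraction of points. If the list had $s=\lceil4/\delta\rceil$ members, inclusion–exclusion would give $1\ge s\delta/2-s^2d/|F|>1$. So it has at most $4/\delta$ members.

Obtain $f'$ by replacing $f$ on $S$ with independent uniform values. Fix a polynomial of degree at most $d$. Outside $S$, it agrees with $f'$ on fewer than $\delta|F|^R/2$ points. By Hoeffding's inequality, the same holds inside $S$, except with probability at most $\exp(-\delta^2|F|^R/8)$.

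There are at most $|F|^{(d+1)^R}$ such polynomials. For large $K$, a union bound gives an $f'$ whose agreement with each of them is below $\delta$. By Fact C, every assignment of polynomials to lines agrees with $f'$ with probability below $2\delta$. Finally, $f'=f$ outside $S$, and the event $z=0$ has probability at most $\delta$. ∎

### 6.2 A test for polynomials

Name the variables of the formula by $\{0,1\}^\ell$, where $\ell=O(\log n)$. Put $r=3\ell+3$, $d=3r$, $t=r+3$ and $\delta=\eta/6$. Let $F$ be a sufficiently large field of size $(\ell/\eta)^{O(1)}$, and fix distinct $s_0,\dots,s_t\in F$.

Write $w=(x_1,x_2,x_3,b_1,b_2,b_3)\in F^r$, with $x_i\in F^\ell$. Let $\Phi$ be the multilinear polynomial that, on Boolean $w$, indicates whether the formula contains the clause "variable $x_i$ has value $b_i$ for some $i\in[3]$".

For a polynomial $Q$ on $F^{r+1}$, put $A(x)=Q(x,0,\dots,0,s_0)$ for $x\in F^\ell$. The test $T_w$ reads $Q$ at $t$ points and checks that
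$$\Phi(w)\prod_{i=1}^3\bigl(A(x_i)-b_i\bigr)=\sum_{i=1}^r(w_i^2-w_i)\,Q(w,s_i).\tag{6}$$

*If the formula is satisfiable, some $Q$ of degree at most $d$ passes every test.* Take $A$ to be the multilinear extension of a satisfying assignment. The left side of (6) has degree at most $2r$ and vanishes on $\{0,1\}^r$. By polynomial division it equals $\sum_i(w_i^2-w_i)H_i(w)$, with $\deg H_i\le2r$. Interpolate in the last coordinate so that $Q(w,s_0)=A(x_1)$ and $Q(w,s_i)=H_i(w)$ for $i\in[r]$.

*If the formula is unsatisfiable, every $Q$ of degree at most $d$ passes $T_w$ for at most a $4d/|F|$ fraction of $w$.* Otherwise (6) is a polynomial identity, by the Schwartz–Zippel lemma. Its left side then vanishes on $\{0,1\}^r$. Setting each variable $x$ to $A(x)$ when this is Boolean, and arbitrarily otherwise, would satisfy every clause.

### 6.3 The Label Cover instance

Let $\kappa_w:F\to F^{r+1}$ be the curve of degree less than $t$ whose values at $s_1,\dots,s_t$ are the query points of $T_w$. Set $U=F^{r+1}$ and $\Gamma=F$.

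A left vertex is a uniform triple $v=(w,y,z)\in F^r\times U\times U$. It defines the map
$$\theta_v(s,\lambda,\mu)=\kappa_w(s)+\lambda y+\mu z.$$
Its labels are the polynomials $P(s,\lambda,\mu)$ such that:

- $P$ has degree at most $td$ in $s$ and at most $d$ in $(\lambda,\mu)$;
- the values $P(s_i,0,0)$, for $i\in[t]$, pass $T_w$.

A random edge at $v$ draws uniform $s,\mu\in F$ and $\lambda\in F\setminus\{0\}$. It goes to $u=\theta_v(s,\lambda,\mu)$ and projects $P$ to $P(s,\lambda,\mu)$.

All vertices, edges and labels can be enumerated in time $|F|^{O(\ell^4)}$, which is the claimed bound.

**Completeness.** If $Q$ passes all tests, label each $u$ by $Q(u)$ and each $v$ by $Q\circ\theta_v$. This satisfies every edge. In particular, if some $v$ has no label, we may report that the formula is unsatisfiable. Otherwise we repeat labels so that all left alphabets have the same size.

**Mixing.** Draw two independent edges at a random $v$. With probability $1-1/|F|$, their vectors $(\lambda,\mu)$ are linearly independent. In that case the two endpoints $u,u'$ are independent and uniform, by the randomness of $y$ and $z$. Thus
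$$\operatorname{Var}_v\bigl(\mathbb E[\varphi(u)\mid v]\bigr)=\operatorname{Cov}\bigl(\varphi(u),\varphi(u')\bigr)\le1/|F|\le\eta.$$

**Soundness.** Suppose the formula is unsatisfiable. Fix left labels $P_v$ and a right labelling $f$, and apply Lemma 11 to $f$.

For fixed $w,s,\lambda$, the pair $(\kappa_w(s)+\lambda y,\ z)$ is uniform. The polynomial $P_v(s,\lambda,\cdot)$ has degree at most $d$, and $\mu$ is independent of everything else. So an edge is satisfied with $u\notin S$ with probability at most $3\delta$.

A satisfied edge with $u\in S$ has $P_v(s,\lambda,\mu)=(Q_i\circ\theta_v)(s,\lambda,\mu)$ for some $i$. Each $Q_i$ passes $T_w$ with probability at most $4d/|F|$. When it fails, $P_v$ and $Q_i\circ\theta_v$ are distinct polynomials of degree at most $(t+1)d$. By the Schwartz–Zippel lemma,
$$\mathrm{val}(G)\le3\delta+\frac4\delta\left(\frac{4d}{|F|}+\frac{(t+1)d}{|F|-1}\right)\le\eta$$
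for a large enough $|F|=(\ell/\eta)^{O(1)}$. ∎
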